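\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newcommand{\head}[1]{\begin{center}\underline{#1}\end{center}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arcosh}{arcosh}
\begin{document}

\title{Finite time collision of sharp fronts for the QG equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Abstract}
We construct solutions of the inviscid, unforced surface quasi-geostrophic equation on the plane in which distinct sharp fronts collide in finite time. Initially the fronts are four disjoint graphs of small slope, in any prescribed Sobolev class. They meet at one point, and the distances between them vanish like a power of the remaining time. For sharp fronts, the semi-uniformity hypothesis in the double exponential bound of C\'ordoba and Fefferman therefore cannot be removed.

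\section{Introduction}

Can two level curves of a temperature carried by the quasi-geostrophic (QG) flow touch in finite time? The question goes back to Constantin, Majda and Tabak [1]. C\'ordoba [2] excluded the closing of a simple hyperbolic saddle. C\'ordoba and Fefferman [3] considered two level curves that are graphs over a fixed interval. They proved that the distance between them is at least $e^{-e^{At+B}}$ if the collapse is \emph{semi-uniform}, that is, if the smallest and the largest distance over the interval stay comparable.

The same question has been studied at length for sharp fronts, where the temperature is piecewise constant and the unknowns are the curves themselves. A collision is then called a splash. Local existence is due to Rodrigo [4] and Gancedo [5], and to Hunter, Shu and Zhang [6] for two asymptotically flat fronts. Computations by C\'ordoba, Fontelos, Mancho and Rodrigo [7] and by Scott and Dritschel [8] indicate that collisions do occur. The theorems so far restrict them. Gancedo and Strain [9] showed that two arcs cannot touch while their curvature is bounded. Further criteria, for generalized QG patches, are in [10, 11].

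Singularities are known for equations with a smoother velocity law, when the patches touch a wall [12, 13] or each other [14] from the start. Splashes are also known for water waves [15], where one solves backward in time from a touching configuration. We know of no earlier proof that separated QG fronts can collide.

In this paper we prove that they can. The mechanism differs from those computed in [7, 8]. We take a thin strip close to its mirror image, the two having opposite temperatures. The speed induced by such a pair does not depend on its thickness, so thin layers obey a first order system that is invariant under vertical dilations. In a certain range this system is elliptic. We show that it has a self-similar solution whose length is $|t|$ and whose thickness is $|t|^p$, with $p>1$. The thin layer approximation thus improves as the collision approaches.

The main work is to correct this profile to an exact solution. Waves longer than the thickness are violently unstable in both directions of time, so we do not solve a Cauchy problem. We obtain the correction by duality, and the initial datum is part of the output. Long waves are controlled by ellipticity in space-time. Short waves are controlled because they all carry momentum in the same direction, a positivity that sets in before ellipticity is lost.

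Treating an unstable interface as an elliptic problem follows the work on vortex sheets of Duchon--Robert [16] and Caflisch--Orellana [17]. Our short wave estimate uses the multiplier of Kato's local smoothing [18], within Friedrichs' approach to equations of mixed type [19].

The result concerns sharp fronts that extend to infinity. We make no claim about smooth temperatures, bounded patches, or stability of the collision.

\head{The Quasi-geostrophic (QG) Equation}

The temperature $\theta(x,y,t)$, $(x,y)\in\R^2$, satisfies
\begin{equation}\label{qg}
(\pa_t+u\cdot\nabla)\theta=0,\qquad u=(-\psi_y,\psi_x),\qquad \psi=(-\Delta)^{-1/2}\theta .
\end{equation}
We consider weak solutions that are odd in $y$, with
\begin{equation}\label{theta}
\theta=-\pi\ \text{ if }\ a(x,t)<y<b(x,t),\qquad \theta=0\ \text{ elsewhere in } y>0,
\end{equation}
where $0<a<b$. The value $-\pi$ only fixes the unit and direction of time. The four fronts are $y=\pm a$ and $y=\pm b$.

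\section{Results}

As in [3], a graph $y=\phi(x,t)$ moves with the flow when $\phi_t=\pa_x\big(\psi(x,\phi,t)\big)$. Put $U=(U_1,U_2)=(a,b)$. Then \eqref{theta} solves \eqref{qg} when
\begin{equation}\label{cde}
U_t+\pa_x\Psi[U]=0,\qquad \Psi_i[U](x)=\sum_{j=1}^2(-1)^j\int_\R H\big(\xi,U_i(x),U_j(x-\xi)\big)\,d\xi ,
\end{equation}
where
\begin{align*}
H(\xi,y,y')&=\frac12\int_0^{y'}\Big(\frac1{\sqrt{\xi^2+(y-s)^2}}-\frac1{\sqrt{\xi^2+(y+s)^2}}\Big)ds\\
&=\frac12\arsinh\frac{y'-y}{|\xi|}-\frac12\arsinh\frac{y'+y}{|\xi|}+\arsinh\frac{y}{|\xi|}.
\end{align*}
For large $|\xi|$ we have $H=O(yy'^2|\xi|^{-3})$, so the integrals converge absolutely. We place the collision at $t=0$ and write $\varrho=(x^2+t^2)^{1/2}$.

\begin{Thm}\label{main}
There are $p\in(1,2)$ and a pair $\bar U=(\bar a,\bar b)$, smooth and homogeneous of degree $p$ on $\{t\le0\}\setminus\{(0,0)\}$, with $0<\bar a<\bar b$, such that the following holds. For every integer $m\ge3$ and every sufficiently small $\eps>0$, there are $\tau>0$, a constant $U_\infty$, and a classical solution $U$ of \eqref{cde} with
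$$U-U_\infty\in C([-\tau,0);H^m(\R))$$
and
\begin{equation}\label{asym}
|\pa_x^j(U-\eps\bar U)|\le \eps^{5/4}\varrho^{\,p-j}\qquad\text{for } |x|\le1,\quad j=0,1,2 .
\end{equation}
On $|x|\ge1$ the $H^m$ norm of $U-U_\infty$ stays bounded, $a$ and $b-a$ are comparable to $\eps$, and the slopes are $O(\eps)$.

In particular, the four fronts are a positive distance apart for each $t<0$, and they all meet at the origin at $t=0$:
$$a(x,t)\sim b(x,t)-a(x,t)\sim\eps\,(|x|+|t|)^p\qquad\text{for } |x|\le1 .$$
\end{Thm}

The proof occupies the rest of the paper. We first find $\bar U$, and then add two corrections. One varies on the scale $\varrho$. The other may oscillate, but it vanishes to high order at the origin.

\head{The thin layer limit}

For constant $U$ write $F(U)=\Psi[U]$. Integrating first in $\xi$ gives
\begin{align*}
F_1&=(a+b)\log(a+b)-2a\log 2a-(b-a)\log(b-a),\\
F_2&=2b\log2b-(a+b)\log(a+b)-(b-a)\log(b-a).
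\end{align*}
This flux is homogeneous of degree one. Put
$$r=\frac{b-a}{b+a},\quad q=\log\frac ba,\quad \Lambda=\log\frac1r,\quad \mu=-\log(1-r^2),\quad d=\mu-\Lambda .$$
Then
$$J(U):=F'(U)=\begin{pmatrix}q+d&\Lambda\\-\Lambda&q-d\end{pmatrix}.$$
The eigenvalues are $q\pm i\sqrt\Delta$, where $\Delta=\Lambda^2-d^2=\mu(2\Lambda-\mu)$. For $r\le1/e$ we have $\Delta>0$.

\begin{Lm}\label{profile}
For some $p\in(1,2)$, the system $U_t+\pa_xF(U)=0$ has a solution $\bar U$ that is smooth and homogeneous of degree $p$ on $\{t\le 0\}\setminus\{(0,0)\}$, with $0<\bar a<\bar b$. Its ratio $r$ takes values in a compact subset of $(0,1/e]$.
\end{Lm}

\begin{proof}
For $U=|t|^p\,\mathcal U(X)$ with $X=x/|t|$, the system reads $(J+X)\,\mathcal U'=p\,\mathcal U$. Let
$$\eta=X+q,\qquad M=d+\Lambda\cosh q=\mu+\frac{2\Lambda r^2}{1-r^2}.$$
Inverting $J+X$, we find the equivalent equations
\begin{equation}\label{ode}
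\frac{dq}{dX}=\frac{2pM}{\eta^2+\Delta},\qquad \frac{d\log \mathcal U_2}{dX}=p\,\frac{\eta+d+\Lambda e^{-q}}{\eta^2+\Delta}.
\end{equation}
The first is a Riccati equation for $\eta$ as a function of $q$. It is solved by $\eta=-2pMy'/y$ if
\begin{equation}\label{sl}
(2pMy')'+\Big(1+\frac{\Delta}{2pM}\Big)y=0 .
\end{equation}

We claim that, for $p>1$ close to $1$, a nontrivial solution of \eqref{sl} has two zeros in the range $\Lambda\ge1$. In that range $(1-r^2)M\le(2\Lambda+1)r^2\le(2\Lambda+1)\mu$. Hence
$$\frac1{1-r^2}\Big(1+\frac\Delta{2M}\Big)\ge1+\mu+\frac{2\Lambda-\mu}{4\Lambda+2}\ge\frac43 .$$
Take the test function $y=\Lambda-1$. Since $|dq|=2r(1-r^2)^{-1}|d\Lambda|$,
\begin{align*}
\int2My'^2dq&\le\int_1^\infty(2\Lambda+1)e^{-\Lambda}d\Lambda=\frac5e,\\
\int\Big(1+\frac\Delta{2M}\Big)y^2dq&\ge\frac83\int_1^\infty(\Lambda-1)^2e^{-\Lambda}d\Lambda=\frac{16}{3e}.
\end{align*}
So the quadratic form of \eqref{sl} is negative on $y$ when $p=1$. It stays negative if we cut $y$ off at a large $\Lambda$ and increase $p$ slightly. The claim follows from Sturm's theorem.

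Let $q_-<q_+$ be consecutive zeros. On $(q_-,q_+)$ the function $X=\eta-q$ increases from $-\infty$ to $+\infty$. The zeros are simple, so $q$ is a smooth function of $1/X$ near each end. Define $\mathcal U_2>0$ by the second equation in \eqref{ode}, and let $\mathcal U_1=e^{-q}\mathcal U_2$. The right side of that equation is $p/X+O(X^{-2})$ and is smooth in $1/X$. Thus $|X|^{-p}\mathcal U$ is smooth and positive up to $1/X=0$ at both ends. This gives the smoothness of $\bar U$ up to $t=0$ for $x\ne0$.
\end{proof}

\head{Waves on flat fronts}

Let $\sigma=\mathrm{diag}(1,-1)$. At a constant $U$ the derivative $\sigma\Psi'[U]$ is a Fourier multiplier $A(U,k)$, with $A(U,0)=\sigma J(U)$. Its dependence on $k$ comes from the kernel $\pa_{y'}H$. The transform of $\frac12(\xi^2+y^2)^{-1/2}$ is the Bessel function
$$K_0(|ky|)=\int_0^\infty\frac{\cos ys}{\sqrt{s^2+k^2}}\,ds .$$
Therefore
\begin{equation}\label{mono}
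A_{ij}(k)-A_{ij}(0)=2(-1)^{i+j}\int_0^\infty\sin(U_is)\sin(U_js)\Big(\frac1s-\frac1{\sqrt{s^2+k^2}}\Big)ds .
\end{equation}
So $A$ is symmetric, even in $k$, and increasing in $|k|$ as a quadratic form. Let $\zeta=|k|(b-a)$ and $\zeta_\pm=\zeta(1\pm r)/r$, and let $\gamma_E$ be Euler's constant. Explicitly,
\begin{align*}
A_{11}&=\gamma_E+\log(\zeta/2)-\log(1-r)+K_0(\zeta_-),\\
A_{22}&=\gamma_E+\log(\zeta/2)-\log(1+r)+K_0(\zeta_+),\\
A_{12}&=K_0(\zeta)-K_0(\zeta/r).
\end{align*}

\begin{Lm}\label{disp}
Let $r\le1/e$ and $B=\pa_k(kA)$.

(i) If $\zeta\le1$, then $\sigma A$ has no real eigenvalue.

(ii) If $\zeta\ge1$, then $B\ge c\log(2+\zeta)\,I$, with an absolute constant $c>0$.
\end{Lm}

\begin{proof}
(i) We need $|A_{11}+A_{22}|<2A_{12}$. By \eqref{mono}, both $A_{11}+A_{22}\pm2A_{12}$ increase with $|k|$. With the plus sign, the value at $k=0$ is $2\mu>0$. With the minus sign, the value at $\zeta=1$ is
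$$\big[2\gamma_E-2\log2+\mu\big]+\big[K_0(\zeta_-)+K_0(\zeta_+)+2K_0(1/r)-2K_0(1)\big].$$
The first bracket is below $-0.23+0.15$. Since $K_0(s)\le e^{1-s}K_0(1)$ for $s\ge1$, the second is at most $(e^{2-e}+e^{-e}+2e^{1-e}-2)K_0(1)<0$.

(ii) Let
$$N(s)=-(sK_0(s))'=\int_0^\infty(s\cosh u-1)e^{-s\cosh u}du .$$
For $s\ge1$ the integrand lies in $[0,e^{-2}]$. When $\cosh u\ge2$ it is at most $e^{-\cosh u}\sinh u$. Hence $0\le N\le e^{-2}(1+\arcosh2)<0.32$. As $\zeta,\zeta_\pm,\zeta/r\ge1$, we obtain
\begin{align*}
B_{11}&=1+\gamma_E+\log(\zeta/2)-\log(1-r)-N(\zeta_-)\ge0.56+\log\zeta,\\
B_{22}&=1+\gamma_E+\log(\zeta/2)-\log(1+r)-N(\zeta_+)\ge0.25+\log\zeta,
\end{align*}
and $|B_{12}|=|N(\zeta)-N(\zeta/r)|\le0.32$. Finally, $0.56\cdot0.25>0.32^2$.
\end{proof}

\head{The form of the solution}

We work in $\R\times(-1,0)$. Fix a smooth positive 1-Lipschitz function $\ell$, equal to $\varrho$ for $|x|\le2$ and to $5/2$ for $|x|\ge3$. Put $h=\eps\ell^p$. These are the local length and thickness, and $h/\ell\le C\eps$. Let $V_0$ be $\eps$ times a fixed smooth pair which equals $\bar U$ for $|x|\le2$, is constant for $|x|\ge3$, and has $a\sim b-a\sim\ell^p$. The value of $V_0$ for $|x|\ge3$ is $U_\infty$.

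Fix an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Let $\Psi^0[U]$ be the integral in \eqref{cde} with the factor $\chi(4\xi/\ell(x,t))$ inserted. Then $\Psi_i[U]=\Psi_i^0[U]+\Gamma(x,U_i(x))$, where
$$\Gamma(x,y)=\sum_j(-1)^j\int\Big(1-\chi\Big(\frac{4(x-x')}{\ell}\Big)\Big)H(x-x',y,U_j(x'))\,dx' .$$
For a pair $V$ we write $\Gamma(V)$ for the pair $\Gamma(x,V_i(x))$. The function $\Gamma$ is always computed from the full $U$.

Let $s=m+5$. For a large integer $n$ define, on $|x|\le4$,
$$W=x\,(x^2+t^2/n^2)^n,\qquad \omega=\sqrt{W_x}.$$
For $|x|>4$ set $\omega(x,t)=\omega(4,t)$. Then $\omega\sim\ell^n$, with constants depending on $n$. Direct differentiation gives
\begin{equation}\label{W}
|W|/\ell+|W_t|\le Cn^{-1/2}\omega^2\qquad(|x|\le4).
\end{equation}
Set
$$Z=\nu\ell\,\pa_x,\qquad \cD=(1+Z)^s,$$
with $\nu=\nu(n)\le 1/(2n)$ so small that $|Z\log\omega|+|Z\log\ell|\le\frac12$. In the coordinate $\int dx/(\nu\ell)$, the inverse of $1+Z$ is convolution with $e^{-u}1_{u>0}$. Hence
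\begin{equation}\label{D}
\|Z^jw/(\ell\omega)\|\le C\|\cD w/(\ell\omega)\|,\qquad j\le s .
\end{equation}
Here and below $\|\cdot\|$ is the norm of $L^2(\Sigma)$, where $\Sigma=\R\times(-\tau_0,0)$. Finally, let $\alpha=(p-1)/3$ and fix an integer $S\ge 3s$ with $\alpha(S-3-s)\ge n$.

The parameters are chosen in this order: $n$ large, then $\eps$, $\tau_0$, $\beta$, $\tau$ small. Constants $C$ depend only on $s$ and the fixed functions above, and \emph{not on $n$}. Constants $C_n$ may depend on $n$. Constants $C_*$ may also depend on $\eps$ and $\tau_0$. We write $o(1)$ for a quantity that tends to zero with $\eps$ when $n$ is fixed.

For functions on the half-plane $t<0$ define
$$\|f\|_Y^2=\sup_{i\in\mathbb Z}\sum_{j\le S}\iint_{2^i<\varrho<2^{i+1}}|(\varrho\pa_x)^jf|^2\,\frac{dx\,dt}{\varrho^{2p}},$$
$$\|v\|_X=\|v/\varrho\|_Y+\|v_x\|_Y+\|v_t\|_Y .$$
We look for a solution
$$U=V+w,\qquad V=V_0+v,\qquad v=\chi_1\tilde v,\qquad \chi_1=\chi(x/2).$$
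An auxiliary function $g$ will pass a smooth error from the equation for $w$ to the equation for $v$. Let $\cS$ be the set of triples $(\tilde v,w,g)$ such that
\begin{gather*}
\|\tilde v\|_X\le\eps^{3/2},\\
\|\cD w/(\ell\omega)\|\le\beta,\qquad \|Z^jw_t/\omega\|\le\beta^{1/2}\quad(j\le s-2),\\
|(\ell\pa_x)^jg|\le\eps^2\ell^{p-1}\quad(j\le S),\qquad \sup_t\|g(t)\|_{H^s(|x|>1)}\le1 .
\end{gather*}
The functions $w$ and $g$ live on $\Sigma$, and are taken to be zero for $t<-\tau_0$.

On squares of side comparable to $\ell$, the trace and Sobolev inequalities give
\begin{equation}\label{sup}
\begin{split}
|(\ell\pa_x)^jv|&\le C_n\eps^{1/2}h\qquad(j<S),\\
|Z^jw|&\le C_*\beta^{1/2}\ell^n\qquad(j\le s-2).
\end{split}
\end{equation}
They also show that $w$ is continuous in time with values in $H^{s-1}$, and that
\begin{equation}\label{sum}
\sum_{i\in\mathbb Z,\ |i|\ge4}\ \sup_t\|w(t)\|^2_{C^{s-2}([i-2,i+2])}\le C_*\beta .
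\end{equation}
In particular, both $V$ and $U$ have $a\sim b-a\sim h$.

\head{The slowly varying correction}

\begin{Lm}\label{ell}
Let $L_0v=v_t+\pa_x(J(\bar U)v)$. There is a bounded linear map $\cR:Y\to X$ with $L_0\cR=I$.
\end{Lm}

\begin{proof}
Extend $J(\bar U)$ to a closed sector slightly larger than the half-plane, keeping it smooth, homogeneous of degree zero and without real eigenvalues. We claim that test functions in the open sector satisfy
\begin{equation}\label{mellin}
\|\varrho^{p}\phi\|_{L^2}\le C\|\varrho^{p+1}L_0^*\phi\|_{L^2}.
\end{equation}
Write $\phi=\varrho^{-p-1}u(\log\varrho,\vartheta)$, with $\vartheta$ the polar angle. The claim becomes $\|u\|_{L^2}\le C\|\mathcal Lu\|_{L^2}$, for a first order elliptic system $\mathcal L$ on a strip, with coefficients depending only on $\vartheta$. Take the Fourier transform in $\log\varrho$. For large frequencies the bound follows from the elliptic estimate $\|\nabla u\|_{L^2}\le C(\|\mathcal Lu\|_{L^2}+\|u\|_{L^2})$ on $H_0^1$. For bounded frequencies it follows from Gronwall's inequality in $\vartheta$, since $u$ vanishes at an endpoint.

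By absorption, \eqref{mellin} remains true if both weights are multiplied by $2^{-\delta|\log_2\varrho-i|}$, for a small $\delta>0$ and any $i$. Extend $f$ by zero to $t>0$, and split it into pieces $f_i$ supported in $2^i<\varrho<2^{i+1}$. By duality, $L_0v_i=f_i$ has a solution with
$$\big\|2^{\delta|\log_2\varrho-i|}\varrho^{-p-1}v_i\big\|_{L^2}\le C\|f\|_Y .$$
Take the solution of least norm, and put $\cR f=\sum v_i$. The series converges geometrically on each dyadic annulus. Interior elliptic regularity, applied in turn to $\pa_x^j\cR f$ for $j\le S$, gives the bound in $X$. No time derivative of $f$ is needed.
\end{proof}

Let $\Pi$ be mollification in $x$ at scale $\ell^{1+\alpha}/8$, by a kernel in $C_c^\infty(-1,1)$ with integral one and vanishing moments of orders $1,\dots,S$. For a triple in $\cS$ define
\begin{gather*}
D=\pa_x\big(\Psi^0[V]-F(V)\big),\qquad Q=F(V)-F(V_0)-J(V_0)v,\\
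f_0=g-\Pi D-\pa_xQ-\pa_x\Gamma(V),\\
E=(1-\Pi)D+(\chi_1^2-1)f_0+\chi_1'J(\bar U)\tilde v+\pa_tV_0+\pa_xF(V_0).
\end{gather*}
If $\tilde v=\cR(\chi_1f_0)$, then $L_0v=\chi_1^2f_0+\chi_1'J(\bar U)\tilde v$, and therefore
\begin{equation}\label{Veq}
V_t+\pa_x\Psi^0[V]+\pa_x\Gamma(V)=g+E .
\end{equation}

\begin{Lm}\label{slow}
On $\cS$ we have $\|\chi_1f_0\|_Y\le C_n\eps^2$ and $\|1_{t>-\tau}\,\cD E/\omega\|\le C_*\tau^{1/2}$.
\end{Lm}

\begin{proof}
The difference $\Psi_i^0[V]-F_i(V)$ is a sum of integrals of
$$\chi(4\xi/\ell)\,\big[H(\xi,V_i(x),V_j(x-\xi))-H(\xi,V_i(x),V_j(x))\big]$$
and of $(1-\chi(4\xi/\ell))H(\xi,V_i(x),V_j(x))$. These integrands are $O\big(h^3\ell^{-1}(h+|\xi|)^{-2}\big)$ and $O(h^3|\xi|^{-3})$, respectively. By \eqref{sup}, the same bounds hold after up to $S-2$ applications of $\ell\pa_x$. For $i=j$ we use here that the singular term of $H$ is, up to the sign of $\xi$, a smooth function of the difference quotient of $V_i$. Hence
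$$|(\ell\pa_x)^jD|\le C_n(h/\ell)^2\qquad(j\le S-3).$$
Three more derivatives on $\Pi D$ cost $\ell^{-3\alpha}=\ell^{1-p}$. So $\|\chi_1\Pi D\|_Y\le C_n\eps^2$. By the vanishing moments and the choice of $S$,
\begin{equation}\label{flat}
|(\ell\pa_x)^j(1-\Pi)D|\le C_n\ell^{n}\qquad(j\le s).
\end{equation}

In the integral for $\Gamma$ we have $|U(x')|\le C\eps\min(1,|x-x'|)^p$, and no derivative falls on $U(x')$. For $0<y\le Ch$ this gives
\begin{equation}\label{far}
|(\ell\pa_x)^i(h\pa_y)^j\Gamma|\le C_{ij}\,\eps^2h\int_0^\infty\frac{\min(1,\xi)^{2p}}{\xi^3}\,d\xi\le C'_{ij}\,\eps^2h ,
\end{equation}
because $p>1$. Thus $\|\chi_1\pa_x\Gamma(V)\|_Y\le C_n\eps^3$. Since $F$ is homogeneous of degree one, the product rule gives $\|\chi_1\pa_xQ\|_Y\le C_n\eps^{-1}\|\tilde v\|_X^2\le C_n\eps^2$. This proves the first bound.

For $|x|\le1$ we have $E=(1-\Pi)D$, and \eqref{flat} applies. For $|x|\ge1$, every term of $E$ is bounded in $H^s$, uniformly in time. For the term with $\Gamma$, note that when $|x|\ge3$ the functions $\pa_x^j\Gamma(V)$, $j\ge1$, are bounded by the convolution of $|U-U_\infty|$ with an integrable kernel. Integration over $-\tau<t<0$ gives the second bound.
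\end{proof}

\head{The equation for the second correction}

Given \eqref{Veq}, the function $U$ solves \eqref{cde} exactly when
\begin{equation}\label{weq}
\cN(w):=w_t+\pa_x\big(\Psi^0[V+w]-\Psi^0[V]+\Gamma(V+w)-\Gamma(V)\big)=-g-E .
\end{equation}
To describe $\cN$ we use the operator of logarithmic order
$$Tf(x)=\int\chi(\xi/h(x))\,\frac{f(x)-f(x-\xi)}{2|\xi|}\,d\xi .$$
We also use the class $\cK$ of operators
$$f\mapsto m_0(x)f(x)+\int_{|\xi|<\ell/2}\kappa(x,\xi)f(x-\xi)\,d\xi,\qquad |m_0|\le C,\quad |\kappa|\le\frac{Ch}{(h+|\xi|)^2}.$$
Across a distance $|\xi|<\ell/2$, our weights change by a factor at most $1+C_n|\xi|/\ell$. Also $\int|\kappa||\xi|\ell^{-1}d\xi=o(1)$. By Schur's test, operators in $\cK$ have norm at most $C$, independent of $n$, on each weighted $L^2$ space used below.

The following facts are read off from the kernels. First, $[\pa_x,T]$ and $\pa_x(T^*-T)$ lie in $\ell^{-1}\cK$. Second, for a function $f$, the kernel of $[T,f]$ is bounded and has a jump of size $f_x$ at $\xi=0$. Hence
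\begin{equation}\label{comm}
[T\pa_x,f]=f_x(T+T')+O(h|f_{xx}|),
\end{equation}
where $T'\in\cK$ has as its symbol $k\pa_k$ of the symbol of $T$. The last term stands for an operator in $\cK$ times a local supremum of $h|f_{xx}|$. Third, $2\phi T\phi\ge T(\phi^2)$ pointwise. So for $f\ge0$,
\begin{equation}\label{pos}
\int f\,\phi\,T\phi\,dx\ge-C\int\sup_{|x'-x|\le 2h}\big(h|f_x|+hf/\ell\big)\,\phi^2dx .
\end{equation}

At a constant $U$ with $a\sim b-a\sim h$, the multiplier $A$ equals $T+m_0+\kappa*$. Here $m_0$ is a bounded diagonal matrix, and
\begin{align*}
\kappa_{ii}&=\frac{\chi(\xi/h)-1}{2|\xi|}+\frac1{2\sqrt{\xi^2+4U_i^2}},\\
\kappa_{12}=\kappa_{21}&=\frac1{2\sqrt{\xi^2+(b-a)^2}}-\frac1{2\sqrt{\xi^2+(b+a)^2}}.
\end{align*}
The kernel $\kappa$ is smooth and even, with $|\pa_\xi^j\kappa|\le C_jh^2(h+|\xi|)^{-3-j}$. Let $\cA$ be the operator obtained by putting $U=V(x,t)$ in these formulas and multiplying $\kappa$ by $\chi(4\xi/\ell)$.

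We call an operator \emph{admissible} if it has the form
$$P=\sigma\pa_t+(\cA+\gamma T+c)\pa_x+eT,$$
where $\gamma,c,e$ are diagonal matrices, measurable in $t$, such that
\begin{gather}
|\gamma|+|c|\le C\eps,\qquad |(\ell\pa_x)^j(\gamma,c,\ell e)|\le C\quad(j\le2),\label{adm1}\\
\sum_{i\in\mathbb Z}\ \sup\big\{|\gamma_x|+|e|:\ |x-i|\le1,\ |x|\ge4,\ -\tau_0<t<0\big\}\le C\eps .\label{adm2}
\end{gather}

\begin{Lm}\label{lin}
For each triple in $\cS$ there is an admissible $P$ such that
$$\sigma\cD\cN(w)=P\cD w+R,\qquad \|R/\omega\|\le C\beta .$$
The coefficients of $P$ depend continuously on $(v,w)$, for local uniform convergence of $s-2$ derivatives in $x$.
\end{Lm}

\begin{proof}
\emph{The linear part.} The singular term of $\sigma(\Psi^0)'[V]w$ is
$$\int\chi(\xi/h)\,G\Big(\frac{V_i(x)-V_i(x-\xi)}{\xi}\Big)\frac{w_i(x)-w_i(x-\xi)}{2|\xi|}\,d\xi,\qquad G(u)=\frac1{\sqrt{1+u^2}}.$$
The other terms have smooth kernels. Replace the difference quotient by $\pa_xV_i(x)$, and replace $V(x-\xi)$ by $V(x)$ in the smooth kernels. This gives
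$$\sigma(\Psi^0)'[V]=\cA+\gamma T+c+K_1,\qquad \gamma_i=G(\pa_xV_i)-1,\qquad c=O(h/\ell).$$
The kernel of $K_1$ is $O\big(h^2\ell^{-1}(h+|\xi|)^{-2}\big)$. It has a jump $O(1/\ell)$ at $\xi=0$, and elsewhere a derivative in $\xi$ costs $(h+|\xi|)^{-1}$. So $\pa_xK_1\in\ell^{-1}\cK$. By \eqref{far}, the term $\sigma\Gamma_y(V)$ can be included in $c$.

Let $\mathcal C$ be the class of operators $fT+\ell^{-1}K$, where $K\in\cK$ and $f=O(1/\ell)$ is diagonal and vanishes for $|x|\ge4$. We have shown that the linear part of $\sigma\cN$ is
$$P_1=\sigma\pa_t+\cA_1\pa_x+(\text{an element of }\mathcal C),\qquad \cA_1=\cA+\gamma T+c .$$
By \eqref{sup}, all these coefficients and kernels keep their bounds under $s+2$ applications of $\ell\pa_x$ or $\xi\pa_\xi$. So commutation with $Z$ preserves the class $\mathcal C$. Moreover $[Z,\pa_t]=-(\ell_t/\ell)Z$, and
$$[Z,\cA_1\pa_x]=\Big([\pa_x,\cA_1]+[\ell,\cA_1]\pa_x\,\ell^{-1}-\cA_1\,\ell_x\ell^{-1}\Big)Z\in\mathcal CZ .$$
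By induction, $[\cD,P_1]\in\sum_{j\le s}\mathcal CZ^j$.

The weighted norm of $Tf$ is bounded by that of $hf_x=o(1)Zf$. So by \eqref{D}, the terms with $j<s$ may be put into $R$. For $j=s$ we write $Z^s$ as $\cD$ minus lower powers of $Z$. This leaves one more term $eT\cD w$, with $e=O(1/\ell)$.

\emph{The nonlinear part.} Here we can afford factors $C_*\ell^{-n_0}$, where $n_0$ depends only on $s$. Indeed each term will contain an extra factor $\pa_x^jw$ with $j\le s-2$. By \eqref{sup} this factor is at most $C_*\beta^{1/2}\ell^{n-j}$.

In the terms with smooth kernels, use $x'=x-\xi$ as the variable of integration. Then no derivative falls on $w(x')$. After $s+1$ derivatives, the Taylor remainder in $w$ is a small multiple of $\pa_x^{s+1}w_i(x)$, plus terms with at most $s$ derivatives of $w$.

The singular term is, for $y=U_i$,
$$I(y)=\frac12\int\chi(\xi/h)\,\mathrm{sgn}\,\xi\ \arsinh[y]\,d\xi,\qquad [y]=\frac{y(x)-y(x-\xi)}\xi .$$
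Differentiate at most $s+1$ times under the integral. We get products of factors $[\pa_x^jy]$ with a smooth function of $[y]$. Each $[\pa_x^jy]$ is an average of $\pa_x^{j+1}y$. Since $s\ge8$, at most one factor in a product involves more than $s-2$ derivatives. If every $j\le s-1$, that factor is bounded in $L^2$ by the local $H^s$ norm of $y$.

The remaining terms have the form
$$\int\Phi(x,\xi)\,\frac{f(x)-f(x-\xi)}{2|\xi|}\,d\xi,\qquad f=\pa_x^sy\ \text{ or }\ f=\pa_x^{s+1}y,$$
where $\Phi$ is $C^2$, is supported in $|\xi|\le h$, and involves only $[y]$ and $[y_x]$. Such a term equals $\Phi(x,0)Tf$, plus a multiple of $f(x)$, plus an integral of $f$ against a kernel that is Lipschitz except for a jump at $\xi=0$. In the last integral we integrate by parts once. Altogether,
$$\pa_x^{s+1}I(y)=G(y_x)T\pa_x^{s+1}y+c[y]\,\pa_x^{s+1}y+e[y]\,T\pa_x^sy+(\text{terms of order at most }s).$$
The coefficients $c[y],e[y]\in C^2$ depend smoothly on $y\in C^6$. The lower derivatives of $I$ have expansions of the same kind.

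Now put $y=V_i+w_i$, and subtract the terms of degree zero and one in $w$. Express $\pa_x^sw$ through $\cD w$ and lower derivatives. We obtain
$$(\gamma'T+c')\pa_x\cD w+e'T\cD w+R',$$
where
$$|(\ell\pa_x)^j(\gamma',c',\ell e')|\le C_*\beta^{1/2}\quad(j\le2),\qquad \|R'/\omega\|\le C_*\beta^{3/2},$$
provided $n$ is large in terms of $s$. For $|x|\ge4$, $V$ is constant near $x$ and $I$ is odd in $w_i$. There $\gamma'$ and $e'$ are at least quadratic in $w$, so \eqref{sum} gives \eqref{adm2}. We conclude by taking $\beta$ small. The continuity of the coefficients is clear from their construction.
\end{proof}

\head{Solving the linear equation}

The next statement is the core of the proof. The instability has growth rates as large as $1/h$, yet the bound below loses nothing. This is possible because no initial or final condition is imposed.

\begin{prop}\label{solve}
Let $P$ be admissible and $f/\omega\in L^2(\Sigma)$. There are $z$ and $\tilde g$ such that $Pz=f+\tilde g$ in $\Sigma$, $\tilde g=0$ for $|x|\ge2$, and
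$$\|z/(\ell\omega)\|\le Cn^{-1/2}\|f/\omega\|,\qquad |(\ell\pa_x)^j\tilde g|\le C_n\ell^{n-1}\|f/\omega\|\quad(j\le S).$$
\end{prop}

\begin{proof}
Take a smooth partition $\eta_\infty^2+\sum_i\eta_i^2=1$ on $\Sigma$. Here $\eta_\infty$ vanishes for $|x|\le3/2$. Each $\eta_i$ is supported in a square in $|x|<2$ of side $\rho\ell_i$, where $\ell_i$ is the value of $\ell$ at its center, and the squares have bounded overlap. The small constant $\rho$ will not depend on $n$. For $\phi\in C_c^\infty(\Sigma;\R^2)$ put $\phi_i=\eta_i\omega\phi$. Let $M_i$ be a mollifier in $(x,t)$ at scale $\lambda\ell_i$, with $\lambda=\lambda(n)$ small. We will prove
\begin{equation}\label{apriori}
\|\omega\phi\|\le Cn^{-1/2}\|\ell\omega P\phi\|+C\Big(\sum_i\|M_i\phi_i\|_{L^2(\R^2)}^2\Big)^{1/2}.
\end{equation}

\emph{Step 1: the multiplier.} Let $\hat T\le C\log(2+h|k|)$ be the symbol of $T$. By Lemmas \ref{profile} and \ref{disp}, there is $c_1>0$ such that, at every value of $V_0$ in $|x|\le2$,
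\begin{equation}\label{gard}
B-c_1\hat T\ge c_1-C\,1_{\zeta\le1}.
\end{equation}
By \eqref{adm2}, we can extend $W$ to $|x|\ge4$ so that there
$$|W|\le2W(4,t),\qquad c_1W_x\ge 16|W|\,(|\gamma_x|+|e|),$$
with $W_x$, $W_{xx}$ and $W_t$ bounded by $C_n$.

We compute $-2\langle P\phi,W\phi\rangle$ term by term.
\begin{itemize}
\item The term $\sigma\pa_t$ gives $\langle W_t\sigma\phi,\phi\rangle$.
\item The term $(m_0+c)\pa_x$ gives $\langle(W(m_0+c))_x\phi,\phi\rangle$.
\item The kernel $\pa_\xi\kappa$ is a symmetric matrix and is odd in $\xi$. Symmetrizing in $x$ and $x-\xi$ gives the kernel $-W_x\,\xi\pa_\xi\kappa$.
\item The term $(1+\gamma)T\pa_x$ gives the commutator \eqref{comm} with $f=(1+\gamma)W$.
\end{itemize}
In the last two items the errors are operators in $\cK$ times $C|W|/\ell+o(1)\omega^2$. The transform of $-\xi\pa_\xi\kappa$ is $\pa_k(k\hat\kappa)$. Let $\cB=T+T'+m_0-(\xi\pa_\xi\kappa)*$. Up to truncation of its kernel, this is the operator with symbol $B(V(x,t),k)$. Using \eqref{W} we get
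\begin{multline*}
-2\langle P\phi,W\phi\rangle\ge\langle W_x\cB\phi,\phi\rangle+\langle f_1T\phi,\phi\rangle\\
-(Cn^{-1/2}+o(1))\|\omega\phi\|^2-C_n\|1_{|x|\ge1}\phi\|^2,
\end{multline*}
where $f_1=\gamma W_x+(\gamma_x-2e)W$.

Next let $\Omega=\tau_0^{-1/2}\,t\,(1-\chi(x))$, so that $|\Omega|\le\tau_0^{1/2}$. For $|x|\ge1/4$, convolution with $\pa_\xi\kappa$ has norm at most $C_*$. Treating the diagonal terms as before, we get
$$-2\langle P\phi,\sigma\Omega\phi\rangle\ge\tau_0^{-1/2}\|1_{|x|\ge1}\phi\|^2+\langle f_2T\phi,\phi\rangle-C_*\tau_0^{1/2}\|\omega\phi\|^2,$$
where $f_2=\sigma\big(((1+\gamma)\Omega)_x-2e\Omega\big)$.

By \eqref{W}, \eqref{adm1} and our extension of $W$, the diagonal matrix $c_1W_x+f_1+f_2$ is nonnegative. We apply \eqref{pos} to its entries, and also to $\eta_\infty^2W_x$. The bounded terms in $|x|\ge1$ are absorbed by $\tau_0^{-1/2}\|1_{|x|\ge1}\phi\|^2$. Commuting the functions $\eta_i\omega$ with $\cB-c_1T$ costs $o(1)\|\omega\phi\|^2$ in total. With $\Xi=W+\sigma\Omega$, we conclude that
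$$-2\langle P\phi,\Xi\phi\rangle\ge\sum_i\langle(\cB-c_1T)\phi_i,\phi_i\rangle-\frac{c_1}8\|\omega\phi\|^2+c_1\|\eta_\infty\omega\phi\|^2 .$$

In the $i$-th term, replace $V$ and $h$ by the values of $V_0$ and $h$ at the center of the square, and remove the truncation. The coefficient of the singularity $1/|\xi|$ does not change, so the error is $(C\rho+o(1))\|\phi_i\|^2$.

By compactness, Lemma \ref{disp}(i) holds for $\zeta\le\zeta_0$, with some $\zeta_0>1$, at all values of $\bar U$. Let $\Pi_i$ be a smooth Fourier cutoff in $x$, equal to $1$ for $\zeta\le1$ and to $0$ for $\zeta\ge\zeta_0$, where $\zeta$ is computed at the center of the square. For $\rho$ small, Plancherel's theorem and \eqref{gard} give
\begin{equation}\label{step1}
\frac{c_1}2\|\omega\phi\|^2\le2|\langle P\phi,\Xi\phi\rangle|+C\sum_i\|\Pi_i\phi_i\|^2 .
\end{equation}

\emph{Step 2: the long waves.} Let $u_i=\Pi_i\phi_i$. Let $P_i=\sigma\pa_t+A\pa_x$, with coefficients frozen as above. By Lemma \ref{disp}(i), $P_i$ is elliptic in $(x,t)$ on the frequency support of $\Pi_i$. Hence
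$$\|\nabla_{x,t}u_i\|\le C\|P_iu_i\|.$$
Write
$$P_iu_i=\Pi_i\eta_i\omega P\phi+\Pi_i[P,\eta_i\omega]\phi-\Pi_i(P-P_i)\phi_i .$$
The commutator is $\omega/\ell$ times a sum of a smooth multiple of $T$ and a bounded operator. The operator $T$ is bounded after composition with $\Pi_i$.

For the last term, let $\tilde\eta_i$ be a cutoff equal to one on the doubled square and supported in the tripled square. The operator $(1-\tilde\eta_i)(P-P_i)$, acting on $\phi_i$, has norm $O(1/\ell_i)$, by the decay of $\pa_\xi\kappa$. The commutator of $\Pi_i$ with $\tilde\eta_i(P-P_i)$ also has norm $O(1/\ell_i)$. This is because the kernel of $\Pi_i$ is smooth and rapidly decreasing at scale $h$, while the coefficients vary at scale $\ell_i$. Finally,
$$\|\tilde\eta_i(P-P_i)u_i\|\le(C\rho+o(1))\|\pa_xu_i\|+C\|u_i\|/\ell_i ,$$
and the first term on the right is absorbed when $\rho$ is small. Summing over $i$ gives
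$$\sum_i\ell_i^2\|\nabla_{x,t}u_i\|^2\le C_n\big(\|\ell\omega P\phi\|^2+\|\omega\phi\|^2\big).$$
On the other hand,
$$\|u_i\|\le C\lambda\ell_i\|\nabla_{x,t}u_i\|+\|M_i\phi_i\|_{L^2(\R^2)}.$$
Insert these bounds in \eqref{step1}, use $|\Xi|\le Cn^{-1/2}\ell\omega^2$, and take $\lambda$ small in terms of $n$. This proves \eqref{apriori}.

\emph{Step 3: duality.} By \eqref{comm} and the symmetry of $\kappa$, the formal adjoint satisfies
$$-P^*=P+(\gamma_x-2e)T+\ell^{-1}K,\qquad K\in\cK .$$
The first two terms form an admissible operator. The last is absorbed in \eqref{apriori} when $n$ is large. So \eqref{apriori} holds for $P^*$.

Now $|\langle f,\phi\rangle|\le\|f/\omega\|\,\|\omega\phi\|$. The Hahn--Banach theorem gives $z$ and functions $g_i$ such that
$$\langle f,\phi\rangle=\langle z,P^*\phi\rangle-\sum_i\langle g_i,M_i\phi_i\rangle ,$$
with $\|z/(\ell\omega)\|\le Cn^{-1/2}\|f/\omega\|$ and $\sum\|g_i\|_{L^2}^2\le C\|f/\omega\|^2$. The function $\tilde g=\sum_i\eta_i\omega M_i^*g_i$ has the required support and bounds.
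\end{proof}

\head{Proof of Theorem \ref{main}}

Give $\cS$ the topology of weak convergence in $L^2_{\rm loc}$. It is then convex, compact and metrizable. For a triple in $\cS$, form $f_0$, $E$, $P$ and $R$ as above. Associate to it the set of all $(\tilde v',w',g')\in\cS$ such that
\begin{equation}\label{map}
\tilde v'=\cR(\chi_1f_0),\qquad P\cD w'=-R-\sigma\cD\big(1_{t>-\tau}E+g'\big)\quad\text{in }\Sigma .
\end{equation}
This set is convex. We check that it is not empty.

By Lemmas \ref{ell} and \ref{slow}, $\|\tilde v'\|_X\le C_n\eps^2\le\eps^{3/2}$. Let $f=-R-\sigma\cD(1_{t>-\tau}E)$. By Lemmas \ref{slow} and \ref{lin}, $\|f/\omega\|\le C\beta$ once $\tau$ is small. Take $z$ and $\tilde g$ from Proposition \ref{solve}, and put
$$w'=\cD^{-1}z,\qquad g'=-\sigma\cD^{-1}\tilde g .$$
Since $C$ does not depend on $n$, for $n$ large we have
$$\|\cD w'/(\ell\omega)\|\le Cn^{-1/2}\beta\le\beta .$$

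The equation $Pz=f+\tilde g$ expresses $z_t$ as $\sum_{j\le2}Z^jz_j$, with $\|z_j/\omega\|\le C_*\beta$. Since $\cD w'_t=z_t-[\pa_t,\cD]w'$, it follows that $\|Z^jw_t'/\omega\|\le C_*\beta\le\beta^{1/2}$ for $j\le s-2$. Finally, $|(\ell\pa_x)^jg'|\le C_n\beta\ell^{n-1}$ for $j\le S$, with exponential decay as $|x|\to\infty$. So $g'$ satisfies its bounds when $\beta$ is small.

The correspondence \eqref{map} has a closed graph. Indeed, the bounds on time derivatives show that, along a convergent sequence in $\cS$, the functions $v$ and $w$ converge locally uniformly together with $s-2$ derivatives in $x$. The coefficients of $P$ therefore converge. By dominated convergence in the integrals, $f_0$, $E$ and $\cN(w)$ converge as distributions. So does $R=\sigma\cD\cN(w)-P\cD w$. The series defining $\cR$ shows that it is weakly continuous on bounded sets. We can thus pass to the limit in \eqref{map}.

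The Kakutani--Fan--Glicksberg theorem [20] states that a correspondence with closed graph and nonempty convex values, from a compact convex subset of a locally convex space to itself, has a fixed point. At a fixed point, \eqref{Veq} holds, and \eqref{weq} holds for $-\tau<t<0$. Hence $U=V_0+v+w$ solves \eqref{cde} there.

The function $U-U_\infty$ is continuous in time with values in $H^{s-1}\subset H^m$, so the solution is classical. The estimate \eqref{asym} follows from \eqref{sup}. The statements for $|x|\ge1$ follow from \eqref{sup} and \eqref{sum}. \qed

\begin{Cor}
The fronts of Theorem \ref{main} stay bounded in $C^{1,p-1}$ up to the collision, with slopes $O(\eps)$. Their maximal curvature is comparable to $\eps|t|^{p-2}$ as $t\to0$.
\end{Cor}

\begin{proof}
By \eqref{sup}, $|U_x|\le C\eps\ell^{p-1}$ and $|U_{xx}|\le C\eps\ell^{p-2}$. This gives the upper bounds. The function $\bar U(\cdot,-1)$ grows like $|x|^p$, so its second derivative is nonzero somewhere. Homogeneity and \eqref{asym} give the lower bound.
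\end{proof}

The argument of [3] uses only the identity for the area between two level curves and the log-Lipschitz continuity of $\psi$. Both hold for our solutions. On a fixed interval around the origin, however, the ratio of the smallest to the largest thickness is of order $|t|^p$. Semi-uniformity holds there only on intervals of length $O(|t|)$, and this is enough to turn the double exponential bound into a collision in finite time.

\end{document}
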